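\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\tr}{\operatorname{tr}}

\title{Finiteness of Unknotting Crossing Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nontrivial knot in $S^3$ can be unknotted by a single crossing change in only finitely many ways, and that an algorithm lists them. Consequently, it is decidable whether a knot has unknotting number one.
\end{abstract}

\maketitle

\section{Introduction}

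In this paper, we study the crossing changes that turn a fixed knot $K\subset S^3$ into the unknot. We show that they form a finite, computable set. For hyperbolic $K$, we prove the same for all crossing changes that lower the genus by at least two. The arguments combine sutured manifold theory with an Euler characteristic count in finite covers.

The unknotting number $u(K)$ is the least number of crossing changes needed to make $K$ trivial. The changes may take place in any diagram, so even a single one ranges over infinitely many isotopy classes of crossing circles. Our motivation is the following long-standing problem, for which see \cite{CL} and \cite{La17}.

\begin{question}[The Unknotting Number One Problem]\label{problem}
Is there an algorithm to decide whether $u(K)=1$? Does a knot have only finitely many unknotting crossing changes?
\end{question}

The first question has been answered for several classes of knots. Kanenobu--Murakami \cite{KaM} treated two-bridge knots, Scharlemann--Thompson \cite{ST89} and Kobayashi \cite{Ko} knots of genus one, Gordon--Luecke \cite{GoL} large algebraic knots, and McCoy \cite{Mc} alternating knots. Coward--Lackenby \cite{CL} answered the second question in genus one. Lackenby gave algorithms for two neighboring problems: unknotting by two or more full twists along a crossing circle \cite{La03} and, under mild hypotheses, splitting a link by one crossing change \cite{La21}. To our knowledge, both parts of Question \ref{problem} have remained open in general, even for hyperbolic knots. We answer them for all knots.

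\begin{mainthm}\label{A}
Let $K\subset S^3$ be a nontrivial knot. Up to equivalence, only finitely many crossing changes turn $K$ into the unknot. Further, there is an algorithm that takes a diagram of $K$ and returns a finite list of unknotting crossing changes in which every equivalence class appears.
\end{mainthm}

\begin{corollary}
It is decidable whether a knot in $S^3$ has unknotting number one.
\end{corollary}

When $K$ is hyperbolic, the proof uses only a drop in the Seifert genus $g$.

\begin{mainthm}\label{B}
Let $K\subset S^3$ be a hyperbolic knot. Up to equivalence, only finitely many crossing changes lower $g(K)$ by two or more, and an algorithm lists them.
\end{mainthm}

\subsection*{Idea of the proof}
Our argument resembles in outline the strategy by which Li \cite{Li} proved finiteness of singular orbits of pseudo-Anosov flows. She traps an unknown curve, the degeneracy curve, on the boundary of a solid torus gut. A structure fixed in advance, in her case Gabai's triangulation \cite{Ga99}, can meet the I-bundle part arbitrarily often, but it has only boundedly many pieces that are not products. This leaves finitely many degeneracy curves, and the orbits are then recovered from them.

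Our degeneracy curve $b$ is the commutator of the two meridians at the crossing. After the crossing is removed from the knot exterior, the drop in genus forces $b$ to behave like a suture on a solid torus gut with four prongs. We do not obtain a lamination of the whole exterior, so Gabai's triangulation is unavailable. In its place we fix finitely many surfaces in a finite cover, dual to the hyperplanes of a cubulation. Each essential intersection with $b$ uses up a definite amount of Euler characteristic, which bounds the length of $b$. We then recover the crossing arc up to homotopy from $b$, and the crossing circle up to isotopy from a Seifert surface.

The central estimate is Theorem \ref{count}. For surfaces embedded in the knot exterior itself, an inequality of this kind is due to Taylor \cite{Ta1}, building on Scharlemann's index \cite{Sc}. Those surfaces are generally too few to bound a length, and our task is to prove it in every finite cover. The device of following a curve that crosses the sutures twice through a hierarchy comes from Taylor's band-taut sutured manifolds \cite{Ta2}. Using a hierarchy to confine a surgery curve to a finite list goes back to \cite{La03}.

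\subsection*{Outline of the paper}
Section \ref{prelim} collects facts on crossing changes and sutured manifolds. Section \ref{heavy} isolates the property of guts that we need, and Section \ref{degeneracy} establishes it for $b$. Theorems \ref{A} and \ref{B} are proved in Section \ref{finite}.

\section{Preliminaries}\label{prelim}

Manifolds and surfaces are orientable, and $\eta(\cdot)$ denotes a regular neighborhood. We use the following standard fact twice.
\begin{itemize}
\item[($*$)] In an irreducible 3-manifold bounded by incompressible tori, let $Q$ be a connected incompressible surface other than a boundary-parallel annulus. Then $Q$ is $\pi_1$-injective, and no essential arc of $Q$ is homotopic rel endpoints into the boundary.
\end{itemize}

\subsection{Crossing Changes}
A \emph{crossing disk} meets $K$ transversely in two points of opposite sign. Its boundary is a \emph{crossing circle}, and an embedded arc in it joining the two points is a \emph{crossing arc}. A \emph{crossing change} is $\pm1$ surgery on a crossing circle. Two crossing changes are \emph{equivalent} if the circles are isotopic in $S^3-K$ and the coefficients agree.

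For a properly embedded arc $a$ in a Seifert surface $F$, let $C(F,a)$ be the boundary of a thin crossing disk meeting $F$ transversely in $a$.

\begin{theorem}\label{known}
Let $K'$ be obtained from a nontrivial knot $K$ by a crossing change.
\begin{enumerate}
\item If $g(K')<g(K)$, then up to isotopy the crossing arc $a$ lies on a minimal genus Seifert surface $F$ for $K$, and the crossing circle is $C(F,a)$ \cite{Ga87}, \cite[Theorem 1.4 and its proof]{ST89}.
\item If $K'$ is trivial, the crossing arc can be isotoped off any given essential torus in the exterior of $K$ \cite{ST88}, \cite[Corollary 3.2]{ST89}.
\item A genus one knot has unknotting number one exactly when it is a doubled knot \cite{Ko,ST89}. Its only unknotting crossing change is the one at the clasp, except that the figure-eight knot has two, one at each clasp \cite{CL}.
\end{enumerate}
\end{theorem}

Let $J$ be the piece of the JSJ decomposition of $S^3-\eta(K)$ containing $\partial\eta(K)$, and put $V=J\cup\eta(K)$. The components of $S^3-V$ are exteriors of nontrivial knots. If $K$ is hyperbolic, then $V=S^3$.

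\begin{definition}
A crossing change from $K$ to $K'$ is \emph{standard} if $J$ is hyperbolic, the crossing circle is $C(F,a)$ for a minimal genus Seifert surface $F\subset V$, and $K'$ bounds a Seifert surface in $V$ of genus at most $g(K)-2$.
\end{definition}

By Theorem \ref{known}(1), the crossing changes in Theorem \ref{B} are standard up to equivalence.

\begin{lemma}\label{standard}
If $g(K)\geq2$, every unknotting crossing change is equivalent to a standard one.
\end{lemma}

\begin{proof}
Take $F$ and $a$ from Theorem \ref{known}(1). Isotope $F$, carrying $a$, to minimize $|F\cap\partial V|$. Then isotope $a$ in $F$ to minimize $|a\cap\partial V|$. Fact ($*$) applies to the pieces of $F$ cut along $\partial V$, so a lift of $a$ traces a path without backtracking in the tree dual to $\partial V$. If $a$ met a torus of $\partial V$, it could not be homotoped off that torus. By Theorem \ref{known}(2), therefore, $a\subset V$, and we may take $K'\subset V$.

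Choose a disk bounded by $K'$ that meets $\partial V$ in the fewest circles. These circles are essential in $\partial V$. If there were any, an innermost subdisk together with the adjacent component of $S^3-V$ would have a ball as regular neighborhood. Pushing the disk out of this ball would lower the count. So $K'$ bounds a disk in $V$, and $K$ is null-homologous in $V$.

It follows that $F$ meets each torus of $\partial V$ in a null-homologous family of curves. Replace $F-V$ by annuli parallel to $\partial V$ and discard closed components. This does not lower the Euler characteristic, so it gives a minimal genus Seifert surface in $V$ that agrees with $F$ near $a$.

If $J$ is not hyperbolic, it is a torus knot exterior, a cable space or a composing space \cite{JS}. Torus knots have $u=g$ \cite{KrM}. In the other two cases $K$ is not null-homologous in $V$.
\end{proof}

\subsection{Sutured Manifolds}
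A \emph{sutured manifold} is a compact oriented 3-manifold $M$ with a family $\gamma$ of disjoint closed curves, the \emph{sutures}, dividing $\partial M$ into subsurfaces $R_+$ and $R_-$. We place Gabai's toral sutures in $R_+$. Call $M$ \emph{injective} if every component of $R_\pm$ is $\pi_1$-injective. It is \emph{taut} if it is also irreducible and $R_\pm$ minimize the Thurston norm in $H_2(M,\gamma)$.

Let $S\subset M$ be a properly embedded oriented surface transverse to $\gamma$. The \emph{decomposition} $M|S$ is obtained by cutting along $S$. The copy $S^+$ whose normal points outward is added to $R_+$, and the other copy $S^-$ to $R_-$. Thus $R_\pm(M|S)$ is assembled from $S^\pm$ and pieces of $R_\pm(M)$ along the components of $\partial S\cap R_\pm(M)$, which we call \emph{seams}. For surfaces $S$ and $\Pi$ in general position, the definition gives
\begin{equation}\label{commute}
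(M|\Pi)|S=(M|S)|\Pi,
\end{equation}
where each surface is understood to be cut along the one before it.

A surface $S$ without spheres in a taut $M$ is \emph{taut} if $M|S$ is taut and no closed seam is null-homotopic in $M$. In that case $S^\pm$ is $\pi_1$-injective in $R_\pm(M|S)$, so $S$ is $\pi_1$-injective in $M$.

\begin{theorem}[Gabai \cite{Ga87}, Theorem 1.8 and its proof]\label{gabai}
Let $N$ be connected, irreducible and atoroidal, with boundary a union of at least three tori. Let $\phi\in H^1(N;\mathbb Z)$ be a nonzero class vanishing on a boundary torus $T$. There are taut sutured manifolds $N=N_0,\dots,N_n$ and taut surfaces $S_i\subset N_i$ disjoint from $T$, with $N_{i+1}$ the component of $N_i|S_i$ containing $T$, such that:
\begin{enumerate}
\item $S_0$ is norm-minimizing and dual to $\phi$, and its boundary is coherently oriented on each torus.
\item $N_n=T\times[0,1]$ with $T=T\times0$. Its sutures form a nonempty family of essential curves on $T\times1$, whose slope we call the degeneracy slope.
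\item For every other slope $t$ on $T$, the Dehn fillings $N_i(t)$ are taut and the $S_i$ are taut in them. In particular, $S_0$ is norm-minimizing in $N(t)$.
\end{enumerate}
\end{theorem}

A \emph{singular surface} in $M$, or in a covering space of $M$, is a map of a compact oriented surface $Q$ that sends boundary to boundary, transversely to the sutures. Following \cite{Sc}, its \emph{index} is
\[I(Q)=|\partial Q\cap\gamma|-2\chi(Q).\]
The components of negative index are the spheres and the disks missing $\gamma$. Let $I^+(Q)$ be the total index of the other components. A \emph{product disk} is a properly embedded disk of index zero.

Cutting $Q$ along a decomposing surface $S$ preserves the index. Indeed, each arc of intersection raises $\chi$ by one, and each of its two endpoints creates one new crossing with the sutures.

\section{Guts and Heavy Sutures}\label{heavy}

Let $b$ be a suture of $M$ and $Q$ a singular surface in a covering space of $M$. Put
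\[\|Q\|_b=\sum_{\tilde b}|\partial Q\cdot\tilde b|,\]
where the sum runs over the components of the preimage of $b$.

\begin{definition}
The suture $b$ is \emph{heavy} if $M$ is injective and $I^+(Q)\geq2\|Q\|_b$ for every singular surface $Q$ in every covering space of $M$.
\end{definition}

The model is a solid torus with four or more longitudinal sutures, like the gut around a singular orbit with an even number of prongs. With only two sutures the solid torus is an I-bundle, and the inequality fails for the meridian disk.

\begin{lemma}\label{extra}
Let $M$ be injective, and let $\omega\subset R_\pm$ be a simple closed curve that is nontrivial in $\pi_1M$. Add the two boundary curves of an annular neighborhood of $\omega$ to the sutures. Then each new suture $b$ is heavy.
\end{lemma}

\begin{proof}
The new manifold is injective because $\omega$ is essential. Let $Q$ be connected. The new sutures are parallel, so together they contribute at least $2\|Q\|_b$ to the index. This suffices unless $Q$ has negative index for the old sutures. In that case $\partial Q$ is empty or null-homotopic in the preimage of the old $R_\pm$, and $\|Q\|_b=0$.
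\end{proof}

\begin{lemma}\label{product}
If $b$ is heavy in $M$ and $D$ is a product disk disjoint from $b$, then $b$ is heavy in $M|D$.
\end{lemma}

\begin{proof}
Up to isotopy, $R_\pm(M|D)$ is $R_\pm(M)$ cut along an arc, so $M|D$ is injective. We recover $M$ by attaching a 1-handle at two arbitrarily small disks centered on the sutures. Given a singular surface in a cover of $M|D$, choose these disks away from the image of its boundary. The cover extends to a cover of $M$, in which the surface has the same index and the same value of $\|\cdot\|_b$.
\end{proof}

The next lemma carries heaviness backward through a decomposition.

\begin{lemma}\label{pullback}
Let $M$ be irreducible, and suppose no component of $R_\pm$ is a compressible torus. Let $S$ be a $\pi_1$-injective surface without spheres, disjoint from the suture $b$. If $b$ is heavy in $M|S$, then it is heavy in $M$.
\end{lemma}

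\begin{proof}
We first remove null-homotopic closed seams. Each of them bounds a disk component of $S$. Let $\mathcal D$ be the set of disk components with boundary in $R_+$; those for $R_-$ are treated alike. Let $D\in\mathcal D$. Since $M|S$ is injective and irreducible, $D^-$ cobounds a ball component of $M|S$ with a disk component $\Delta_D$ of $R_+(M|S)$. This disk consists of one planar piece of $R_+(M)$ and positive copies of members of $\mathcal D$.

Suppose every $\Delta_D$ contained such a copy. By counting, each would contain exactly one, and the planar pieces would be annuli that close up into compressible tori of $R_+(M)$. So some $\Delta_D$ contains none. That $D$ is boundary-parallel, and deleting it from $S$ only deletes a ball from $M|S$. Repeating this, we may assume that all closed seams are essential. The pieces into which the seams cut $R_\pm(M|S)$ are then $\pi_1$-injective in it.

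Now lift everything to a covering space, and let $Q$ be a singular surface transverse to $S$. Suppose $Q$ cut along $S$ has a component $Q_0$ of negative index. If it is a sphere, discard it. Otherwise it is a disk whose boundary lies in $R_+(M|S)$, say, and is null-homotopic there.

If $\partial Q_0$ meets no seam, it is null-homotopic in a single piece. When this piece lies in $R_+(M)$, the disk $Q_0$ is a component of $Q$, and we discard it. When the piece lies in $S^+$, compress $Q$ along the null-homotopy and push the two new disks off $S$.

If $\partial Q_0$ meets a seam, lift it to a loop in the universal cover of $R_+(M|S)$. The lifted seams separate, so some subarc $\sigma$ of $\partial Q_0$ between consecutive seam crossings is homotopic rel endpoints, within its piece, into a seam. When the piece lies in $R_+(M)$, homotope $\sigma\subset\partial Q$ across the seam. When it lies in $S^+$, boundary-compress $Q$ along the homotopy and push the two new half-disks off $S$. Both moves lower $|\partial Q\cap\partial S|$.

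Each move lowers the lexicographic triple consisting of $|\partial Q\cap\partial S|$, the number of circles in the preimage of $S$, and the number of components. We thus reach a surface $Q'$ whose pieces all have nonnegative index. No move changes $\|\cdot\|_b$. No move increases $I^+$ either: a compression lowers the index by $4$, and every component has index at least $-4$; a boundary compression lowers it by $2$, and every component with boundary has index at least $-2$. Applying heaviness in $M|S$ to the pieces of $Q'$ gives
\[I^+(Q)\geq I(Q')\geq2\|Q\|_b.\]

Finally, run the procedure on a singular disk with boundary in $R_\pm(M)$. Only components of negative index can arise, so $Q'$ is empty. The original boundary is then a product of conjugates of the discarded boundaries, each of which is null-homotopic in $R_\pm(M)$. Hence $M$ is injective.
\end{proof}

\begin{lemma}\label{two}
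Let $M$ be taut, and let $\Pi\subset M$ be a properly embedded oriented surface with $I(\Pi)=2$. Suppose every component of $\Pi$ meets $\gamma$ and no closed seam of $\Pi$ is null-homotopic in $M$. Then $M|\Pi$ or $M|(-\Pi)$ is injective.
\end{lemma}

\begin{proof}
Discard the components of $M$ that miss $\Pi$. Tautness gives $\chi(R_+)=\chi(R_-)$, so each of the four surfaces $R_\pm(M|(\pm\Pi))$ has Euler characteristic $\chi(R_+)+\chi(\Pi)$. Their closed components are components of $R_\pm(M)$, and so are incompressible.

Suppose neither decomposition is injective. Compress $R_+$ or $R_-$ once in each, and map the results to $M$. We get oriented surfaces $\Sigma_1,\Sigma_2$ without spheres, each of Euler characteristic $\chi(R_+)+\chi(\Pi)+2$. They are homologous rel boundary to $R_++\Pi$ and $R_+-\Pi$.

The sutures cut $\partial\Pi$ into $|\partial\Pi\cap\gamma|$ arcs and some circles. Each of these occurs once in $\partial\Sigma_1$ and once, reversed, in $\partial\Sigma_2$. Gluing along them gives a singular surface $\Sigma$ that represents $2[R_+]$, whose boundary doubly covers $\gamma$, and for which
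\[\chi(\Sigma)=2\chi(R_+)+4-I(\Pi)>2\chi(R_+).\]
The gluing creates no sphere, since the closed seams are essential.

On the other hand, $\chi(\Sigma)\leq2\chi(R_+)$ in each component of $M$. In a ball, this holds because $\Sigma$ has at most two boundary curves. In any other component the sutures have infinite order, so $\Sigma$ contains no disk. The bound then follows from tautness and the equality of the singular and embedded Thurston norms \cite[Corollary 6.18]{Ga83}, applied to the double of $M$ along $R_\pm$. This is a contradiction.
\end{proof}

\section{The Degeneracy Curve of a Crossing Change}\label{degeneracy}

Fix a standard crossing change along $C(F,a)$. It is supported in a ball $B=\eta(a)$ meeting $F$ in a band. In suitable coordinates, $K\cap B$ and $K'\cap B$ are the rational tangles of slopes $1$ and $-1$.

\begin{definition}
The \emph{degeneracy curve} $b\subset\partial B$ is the boundary of the disk in $B$ that separates the two strands of $K'\cap B$.
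\end{definition}

Each strand of $K\cap B$ has both ends on one side of $b$, and the two strands form a clasp. Removing a neighborhood of $b$ from the four-holed sphere $\partial B\cap J$ leaves two pairs of pants $P_\pm$. The sphere divides $J$ into $W=J\cap B$ and the rest, $X$.

The exterior of a clasp is the Hopf link exterior $T^2\times[0,1]$ with a vertical arc removed. Thus $W=\Theta\times[0,1]$ for a one-holed torus $\Theta$, and $b$ is the core of $\partial\Theta\times[0,1]$. The strands have meridians $w_+\times1$ and $w_-\times0$, where $w_\pm\subset\Theta$ meet once, and $P_\pm$ is the corresponding copy of $\Theta-\eta(w_\pm)$. The meridians $x,y$ at the two ends of $a$, joined along $a$, freely generate $\pi_1W$. By Nielsen's theorem on bases of $\pi_1\Theta$, up to conjugacy and inversion,
\begin{equation}\label{commutator}
b=[x,y].
\end{equation}

The manifold $X$ is the complement in $V$ of the handlebody $\eta(K)\cup B$. Let $m_1,m_2$ be meridians of the two arcs of $K-B$. The curves $b,m_1,m_2$ are the meridians of the three edges of a theta graph spine of this handlebody, and they divide its boundary into $P_+$ and $P_-$. In $H_1(X)$ they are nonzero, and no two agree up to sign. In particular, $P_\pm$ is incompressible in $X$. Also, $X$ is irreducible because $J$ is.

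Glue $P_+$ to $P_-$ by a homeomorphism that reverses the boundary orientation and matches parallel boundary curves. This turns $X$ into an irreducible manifold $N$ bounded by tori, containing an incompressible pair of pants $P$. The annulus around $b$ closes up to a torus $T$. Let $\lambda=P\cap T$. Since $N$ has at least three boundary tori, $T$ is incompressible.

\emph{For the rest of this section, assume that $b$ is loxodromic in $\pi_1J$.}

\begin{lemma}
The manifold $N$ is atoroidal.
\end{lemma}

\begin{proof}
A torus in $J$ is boundary-parallel, bounds a solid torus, or lies in a ball. No torus in $X$ is parallel in $J$ to $\partial\eta(K)$. Otherwise $K'$ would have winding number one in a tubular neighborhood of $K$, giving $g(K')\geq g(K)$.

Let $T'\subset N$ be an incompressible torus meeting $P$ minimally. Suppose first that $T'\subset X$. A solid torus in $J$ bounded by $T'$ would lie in $X$, so there is none. Suppose $T'$ lies in a ball of $J$. The circles of $T'\cap F$ bound disks in $F$, which miss $B$, so they can be removed by an isotopy in $X$. The complement of $F$ is $\pi_1$-injective in $J$, so $T'$ compresses there and hence in $X$, a contradiction. Thus $T'$ is parallel in $X$ to a component of $\partial V$.

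Otherwise $P$ cuts $T'$ into annuli. For homological reasons, both ends of such an annulus $A$ are parallel to the same curve $s\in\{b,m_1,m_2\}$. Together with an annulus in $\partial X$, the annulus $A$ forms a torus, which we push into $X$. This torus lies in no ball of $J$, because $s$ is nontrivial in $\pi_1J$. Nor is it boundary-parallel: $b$ is loxodromic, and a meridian of $K$ is peripheral only at $\partial\eta(K)$. So it bounds a solid torus in $X$. Since $s$ bounds a disk in $S^3$ outside this solid torus, $s$ is a longitude, and $A$ is parallel into $\partial X$. By minimality, $A$ runs from $P_+$ to $P_-$. These annuli assemble into a boundary-parallel torus of $N$.
\end{proof}

Linking number with $K'$ defines a class in $H^1(X)$ that vanishes on $b$ and is $\pm1$ on each $m_j$. Its restrictions to $P_\pm$ match, so it extends over $N$. Adding a multiple of the class dual to $P$, we obtain an extension $\phi$ that vanishes on $T$. Apply Theorem \ref{gabai} to $\phi$. After an isotopy, $S_0\cap P$ consists of one arc from $m_1$ to $m_2$ and some circles parallel to $\lambda$.

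\begin{lemma}\label{slope}
The degeneracy slope is $\lambda$.
\end{lemma}

\begin{proof}
Cut $S_0$ along $P$, and rejoin the two copies of each circle of intersection by nested annuli running past $b$. This gives a surface in $X$ of Euler characteristic $\chi(S_0)+1$. It has one boundary curve, which meets each of $P_\pm$ in one arc. Let $w\subset\Theta$ be a curve of class $w_+\pm w_-$. The annulus $w\times[0,1]\subset W$ also meets each of $P_\pm$ in one arc joining the two meridians. Glue the two surfaces along these arcs. For one choice of sign the union is orientable, and it spans $K$. Closed components have $\chi\leq0$, so
\[-\chi(S_0)\geq2g(K)-2.\]

The filling $N(\lambda)$ is obtained from $V-\eta(K')$ by gluing two meridional annuli, namely $P_\pm$ capped off along $b$. A Seifert surface for $K'$ in $V$ of genus $g'\leq g(K)-2$ glues up along one arc to a surface with $\chi=-2g'$. Its class differs from $[S_0]$ by a multiple of the class of the glued annulus, which has norm zero. So $[S_0]$ has norm at most $2g(K)-4$ in $N(\lambda)$, and Theorem \ref{gabai}(3) gives the lemma.
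\end{proof}

For either orientation of $P$, the decomposition $N|P$ is $X$ with sutures $b,m_1,m_2$.

\begin{proposition}\label{bheavy}
For some orientation of $P$, the suture $b$ is heavy in $N|P$.
\end{proposition}

\begin{proof}
For $i\geq1$, a \emph{holed square} in $N_i$ is a properly embedded annulus with inner boundary $\lambda\subset T$, whose outer boundary crosses the sutures exactly twice. Let $\Pi\subset N_i$ be a holed square, or let $\Pi=P$ if $i=0$. In both cases $I(\Pi)=2$. Decomposing along $\Pi$ creates one suture from $T$, which we call $b$. Say that $\Pi$ is \emph{good} if $b$ is heavy in $N_i|\Pi$ for some orientation of $\Pi$. We prove by downward induction on $i$ that every such $\Pi$ is good.

Fix a slope $t$ meeting $\lambda$ once, and put $Y_i=N_i(t)$. By Lemma \ref{slope}, $Y_i$ is taut and $S_i$ is taut in it.

Call a surface $S\subset N_i$ \emph{efficient} if it misses $T$, is taut in $Y_i$, and cuts $\Pi$ into pieces of nonnegative index. When $i=0$ we only consider $S=S_0$, which is efficient. For efficient $S$, the pieces are disks and nested annuli $A_0,\dots,A_k$. Here $\lambda\subset A_0$, and consecutive annuli meet along circles of $S\cap\Pi$. The total index is $2$, so the outer boundary of $A_k$ crosses the sutures twice or not at all. Call $S$ \emph{regular} if $k=0$ and there are two crossings. In that case $A_0$ is a holed square and the other pieces are product disks.

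The hypotheses of Lemma \ref{pullback} hold for an efficient $S$ in $N_i|\Pi$. This manifold is irreducible, and the closed components of its $R_\pm$ are components of $R_\pm(N_i)$. Moreover, $S$ is $\pi_1$-injective and is cut only along arcs and essential circles. By \eqref{commute}, therefore,
\begin{equation}\label{criterion}
\text{$\Pi$ is good if $b$ is heavy in $(N_i|S)|\Pi$ for some orientation of $\Pi$.}
\end{equation}

\smallskip\noindent\emph{Step 1: If some efficient $S$ is not regular, then $\Pi$ is good.}
Since $\lambda$ is a longitude of the filling solid torus, $\Pi$ extends in $Y_i$ to its core. Slide the core along $\Pi$ to the middle of $A_k$ if the outer boundary of $A_k$ misses the sutures, and to the middle of $A_{k-1}$ otherwise. This shrinking of $\Pi$ is realized by an ambient isotopy of $Y_i$, so we may instead keep $\Pi$ fixed and move $S$.

Afterward, $S$ is still efficient, and it cuts $\Pi$ into $A\sqcup\Pi'$. Here $A$ is an annulus from $\lambda$ to a curve $\omega\subset R_\pm(Y_i|S)$, every component of $\Pi'$ meets the sutures, and $I(\Pi')=2$.

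Cutting $N_i|S$ along $A$ gives a manifold homeomorphic to $Y_i|S$, with $\lambda$ corresponding to $\omega$. Since $\lambda$ is nontrivial in $\pi_1N$, the curve $\omega$ is nontrivial in $\pi_1(Y_i|S)$. If $\Pi'$ has a closed seam, that seam is an essential circle of $S$, so it is nontrivial too. By Lemma \ref{two}, we can orient $\Pi$ so that $(Y_i|S)|\Pi'$ is injective.

We get $(N_i|S)|\Pi$ from this manifold by drilling out the core and decomposing along $A$. The effect is to add two sutures parallel to $\omega$, one of which is $b$. Lemma \ref{extra} and \eqref{criterion} show that $\Pi$ is good.

\smallskip\noindent\emph{Step 2: A holed square $\Pi$ is good if it is disjoint from an embedded annulus $A$ joining a curve of slope $\lambda$ on $T$ to a curve in $R_\pm(N_i)-T$.}
Let $S$ be the frontier of $\eta(A\cup T)$. In $Y_i$ this is a boundary-parallel annulus, and its core is nontrivial as in Step 1. Orient it so that it cuts off a product solid torus. Then $S$ is taut in $Y_i$ and meets $\Pi$ in one circle parallel to $\lambda$. Step 1 applies.

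\smallskip\noindent\emph{Step 3: Holed squares in $N_n$ are good.}
The sutures of $N_n=T\times[0,1]$ have slope $\lambda$, and there are at least two. The outer boundary of $\Pi$ also has slope $\lambda$, so both of its crossings lie on one suture. A push-off of another suture is disjoint from $\Pi$. It is joined to $T$ by an annulus in the solid torus obtained by cutting along $\Pi$. Step 2 applies.

\smallskip\noindent\emph{Step 4: For $1\leq i<n$, either $\Pi$ is good or it can be isotoped so that $S_i$ is efficient.}
Isotope $\Pi$ through holed squares to minimize first $|\partial\Pi\cap\partial S_i|$ and then the number of circles of $\Pi\cap S_i$. No circle is trivial in either surface, since both are $\pi_1$-injective and $N_i$ is irreducible.

Suppose some piece of $\Pi$ is a disk missing the sutures. Its boundary crosses the seams and bounds a disk in $R_+(N_i|S_i)$, say. The seams meet this disk in arcs, and an outermost arc cuts off a half-disk $D$. If $D\subset R_+(N_i)$, then $\partial\Pi$ and $\partial S_i$ form a bigon, contrary to minimality. So $D\subset S_i$, and $D$ is bounded by an arc $\delta$ of $\Pi\cap S_i$ and an arc in $R_+(N_i)$. Passing to an outermost such arc, we may assume $D\cap\Pi=\delta$.

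Both ends of $\delta$ lie on the single arc of the outer boundary of $\Pi$ that lies in $R_+(N_i)$. Hence $\delta$ cuts off a subsurface $\Pi_0$ that misses the sutures. If $\Pi_0$ were a disk, then $\Pi_0\cup D$ would cobound a ball with a disk in $R_+(N_i)$. The rest of $\Pi$ reaches $T$ and so lies outside the ball. Pushing $\Pi_0$ across the ball would contradict minimality. So $\Pi_0$ is an annulus containing $\lambda$. A push-off of $\Pi_0\cup D$ is disjoint from $\Pi$, and Step 2 applies.

\smallskip\noindent\emph{Step 5: The induction.}
Let $0\leq i<n$. By Steps 1 and 4, we may assume $S_i$ is regular. The holed square $A_0\subset N_{i+1}$ is good by induction, and we orient $\Pi$ accordingly. The other components of $N_i|S_i$ are injective, and the other pieces of $\Pi$ are product disks. Lemma \ref{product} and \eqref{criterion} show that $\Pi$ is good.
\end{proof}

We now put $W$ back and obtain the main estimate.

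\begin{theorem}\label{count}
Let $p\colon J_0\to J$ be a finite cover, and let $\Sigma\subset J_0$ be a properly embedded incompressible surface with no sphere or disk components. Then $\Sigma$ can be isotoped so that
\[|\Sigma\cap p^{-1}(b)|\leq-4\chi(\Sigma).\]
\end{theorem}

\begin{proof}
Isotope $\Sigma$ to minimize the left side, and let $E$ be the exterior of $p^{-1}(b)$ in $J_0$. It is irreducible, since $b$ has infinite order in $\pi_1J$. By minimality, $\Sigma\cap E$ is incompressible in $E$. Consider a component $\Sigma_0$ with $k>0$ punctures, and put $Q=\Sigma_0\cap E$. It suffices to show that $k\leq-4\chi(\Sigma_0)$.

Isotope $Q$ so that $\partial Q$ meets the preimage of $\partial P_\pm$ minimally, and so that no circle of intersection with the preimage of $P_\pm$ bounds a disk in $Q$. Each puncture then meets the preimages of $P_+$ and $P_-$ once each. Lift $Q$ to the cover $\widehat E$ corresponding to $\pi_1Q$. By ($*$), \emph{distinct punctures lie on distinct components of $\partial\widehat E$.}

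The pants $P_\pm$ cut $J-\eta(b)$ into copies of $X$ and $W$. Their preimages cut $Q$ into surfaces $Q_X$ and $Q_W$, which lie in covers of $X$ and $W$. Define $I(Q_W)$ by counting crossings with $b$, $w_+\times1$ and $w_-\times0$. Arrange that each boundary arc created by the cutting crosses exactly one marked curve, and that uncut boundary circles cross none. Each arc of intersection raises $\chi$ by one and accounts for two boundary arcs, so
\begin{equation}\label{sum}
I(Q_X)+I(Q_W)=-2\chi(Q)=-2\chi(\Sigma_0)+2k.
\end{equation}

No component of $Q_X$ has negative index. Its $k$ crossings with $b$ lie on distinct lifts of $b$, so $\|Q_X\|_b=k$. Proposition \ref{bheavy} gives $I(Q_X)\geq2k$.

Next, take a component of $Q_W$ that crosses $b$ in $j$ points and the curves $w_\pm$ in $l$ points. We claim that its index is at least $j/2$. This is clear unless it is a disk, whose index is $j+l-2$. The number $j$ is even, and the claim holds for $j\geq4$. If $j=0$, the boundary is null-homotopic in $\Theta\times0$ or $\Theta\times1$. Then $l$ is even, and it is nonzero because trivial circles were removed. If $j=2$, we need only exclude $l=0$.

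In that case the disk gives a proper homotopy in $\Theta$ between an arc missing $w_+$ and an arc missing $w_-$. Since $w_+$ and $w_-$ fill $\Theta$, these arcs are inessential. So the side of the disk over $P_+$ is homotopic into $\partial\widehat E$, and its two ends lie on the same puncture. But each puncture meets the preimage of $P_+$ only once. This proves the claim.

Summing over components gives $I(Q_W)\geq k/2$. By \eqref{sum}, $-2\chi(\Sigma_0)\geq k/2$.
\end{proof}

\section{Finiteness of Crossing Changes}\label{finite}

We use the following classical algorithms \cite{Ma}. One can compute the genus of a knot and the JSJ decomposition of its exterior, and decide whether two Haken manifolds with boundary pattern are homeomorphic. When $J$ is hyperbolic, it contains finitely many incompressible, boundary-incompressible surfaces of given Euler characteristic up to isotopy, and one can list them.

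\begin{lemma}\label{homotopy}
Suppose $J$ is hyperbolic. One can compute a finite set of homotopy classes of arcs in $(J,\partial\eta(K))$ containing the crossing arc of every standard crossing change.
\end{lemma}

\begin{proof}
The interior of $J$ has a decomposition into ideal hyperbolic polyhedra \cite{EP}, whose vertices can be taken algebraic by rigidity. Candidate decompositions can be enumerated and checked in exact arithmetic, so a search finds one together with a homeomorphism to the interior of $J$. This gives the holonomy of $\pi_1J$.

By Wise \cite{Wi}, $\pi_1J$ is virtually compact special. Thus some finite cover $J_0$ has $\pi_1J_0\cong\pi_1Z$, where $Z$ is a compact nonpositively curved cube complex with embedded two-sided hyperplanes. Find such data by enumerating covers, cube complexes, and pairs of mutually inverse homomorphisms. Construct a piecewise linear map $f\colon J_0\to Z$ that induces the isomorphism and is transverse to each hyperplane $h$. Put
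\[L=4\sum_h\chi_-\bigl(f^{-1}(h)\bigr),\]
where $\chi_-$ is the sum of $\max(0,-\chi)$ over components. None of these choices depends on a crossing change.

Consider a standard crossing change whose degeneracy curve $b$ is loxodromic. Let $\beta\in\pi_1J_0$ represent a component of the preimage of $b$. The lifts of $h$ are dual to a tree on which $\pi_1J_0$ acts, with translation length $\ell_h$. Compress $f^{-1}(h)$ as far as possible and discard spheres and disks. This does not increase $\chi_-$, and it can be realized by changing the equivariant map from the universal cover of $J_0$ to the tree. A loop that crosses the resulting surface $k$ times therefore has $\ell_h\leq k$. By Theorem \ref{count},
\[\sum_h\ell_h(\beta)\leq L.\]

An infinite order deck transformation of $\widetilde Z$ preserves a combinatorial geodesic, since the action is free and has no inversions \cite{Ha}. The geodesic for $\beta$ crosses no hyperplane twice, so its period is $\sum_h\ell_h(\beta)$. Hence $\beta$ is conjugate to an edge loop of $Z$ of length at most $L$. There are finitely many such loops, and $\beta$ is conjugate in $\pi_1J$ to a nonzero power of $b$. This gives a computable bound on the hyperbolic translation length of $b$. We obtain a computable $\tau\geq2$ with $|\tr b|\leq\tau$. The same bound holds trivially if $b$ is not loxodromic.

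Let $\Lambda$ be the peripheral subgroup of $K$. Normalize the holonomy so that the meridian is $x=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The homotopy class of $a$ is a double coset $\Lambda q\Lambda$, and the meridian at its far end is $y=qx^{\pm1}q^{-1}$. If $c$ is the lower left entry of $q$, then $\tr[x,y]=2+c^4$. By \eqref{commutator}, $|c|^4\leq\tau+2$.

The value $c=0$ gives the trivial class. For the others, choose a cusp neighborhood small enough to meet the polyhedra only in standard neighborhoods of their ideal vertices. Let its lift at $\infty$ be the horoball of height $r$. The distance from this horoball to its $q$-translate is $2\log(r|c|)$, which is bounded. After translating by $\Lambda$, the common perpendicular lies in a computable compact box. Develop polyhedra until the box is covered. Then $q(\infty)$ is one of their finitely many ideal vertices, and it determines $\Lambda q\Lambda$.
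\end{proof}

A homotopy class contains infinitely many isotopy classes of framed arcs. The Seifert surface removes this ambiguity.

\begin{lemma}\label{isotopy}
Let $F\subset J$ be an incompressible Seifert surface, and let $\alpha$ be a homotopy class of arcs in $(J,\partial\eta(K))$. All embedded arcs $a\subset F$ in the class $\alpha$ give isotopic circles $C(F,a)$. One can decide whether such an arc exists, and find one if it does.
\end{lemma}

\begin{proof}
Work in the universal cover of $J$, with the tree dual to the lifts of $F$. The lifts meeting a plane over $\partial\eta(K)$ cross it in coherently cooriented parallel lines. They therefore form a geodesic in the tree, and each meets the plane in just one line. In particular, if $\alpha$ is trivial then $a$ is inessential in $F$, and the lemma is clear.

Otherwise $\alpha$ determines two distinct planes. The lifts of $F$ meeting both are the edges common to two geodesics, so they form a consecutive sequence $\widetilde F_i$, possibly empty or infinite. Each determines one homotopy class $a_i$ of arcs in $F$. Every arc of $F$ in the class $\alpha$ belongs to some $a_i$.

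Suppose $a_i$ is represented by an embedded arc and $\widetilde F_{i+1}$ exists; the case of $\widetilde F_{i-1}$ is symmetric. In $J$ cut along $F$, the arcs $a_i$ and $a_{i+1}$ lie on opposite copies of $F$. Together with two arcs across the boundary annulus, they bound a singular disk. Apply the loop theorem for boundary patterns \cite[Proposition 2.1]{Jo} to two faces: a band around $a_i$, and the union of the boundary annulus with the opposite copy of $F$. Both faces are incompressible, so we obtain an embedded disk that runs over the band exactly once. This is a product disk with one side $a_i$, and its opposite side is an embedded arc in the class $a_{i+1}$.

Slide $a_i$ across this disk, framed by the normal direction of the disk. At the start and finish this framing is tangent to $F$, and at the endpoints of the arc it stays parallel to $K$. So $C(F,a_i)$ is isotopic to $C(F,a_{i+1})$. Homotopic embedded arcs in $F$ are isotopic, and the first statement follows. We also see that if one $a_i$ has an embedded representative, then all do.

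For the algorithm, take a basepoint on $\partial F$ and write $\alpha=\Lambda q\Lambda$. Represent $q$ by a loop that meets $F$ in $d$ points. If the two geodesics share an edge, they share one within distance $d+1$ of both the base edge and its $q$-translate. So the sequence is nonempty exactly when $x^{-i}qx^{j}\in\pi_1F$ for some $|i|,|j|\leq d+1$. Membership in finitely generated subgroups of 3-manifold groups is decidable \cite{FW}. If such an element exists, write it as a loop in $F$ by search, and test whether the resulting arc has an embedded representative.
\end{proof}

\begin{proposition}\label{list}
Given $K$, one can compute a finite list of crossing changes that contains every standard one up to equivalence.
\end{proposition}

\begin{proof}
If $J$ is not hyperbolic, take the empty list. Otherwise list the Seifert surfaces $F\subset J$ of genus $g(K)$ up to isotopy, and the classes $\alpha$ of Lemma \ref{homotopy}. For each pair $(F,\alpha)$, Lemma \ref{isotopy} supplies at most one crossing circle. Take both coefficients on each.
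\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Compute $g(K)$. If $g(K)\geq2$, then by Lemma \ref{standard} every unknotting crossing change appears in the list of Proposition \ref{list}. Perform each change on the list, and keep those that yield the unknot.

If $g(K)=1$, then by Theorem \ref{known}(3) it suffices to recognize doubled knots. The doubles of the unknot are the twist knots. Only finitely many have the same determinant as $K$, and we compare $K$ with each. The knot $K$ is a double of a nontrivial knot exactly when $J$, marked by the meridian of $K$, is homeomorphic to the Whitehead link exterior marked by a meridian. This is decidable as well. In either case, a homeomorphism found by search locates the crossing circles of the clasps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
These crossing changes are standard by Theorem \ref{known}(1). Perform each change in the list of Proposition \ref{list}, compute the genus of the result, and keep those for which it is at most $g(K)-2$.
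\end{proof}

\section{Further Questions}

Our algorithm finds its cube complex by an unbounded search, so we obtain no estimate on the running time or on the length of the list.

\begin{question}
Is deciding whether $u(K)=1$ in NP? Is the number of unknotting crossing changes bounded by a polynomial in the crossing number of $K$?
\end{question}

The drop in genus is what identifies the degeneracy slope in Lemma \ref{slope}. We have no such control over the first of two successive crossing changes.

\begin{question}
Is it decidable whether $u(K)\leq2$? Is it decidable whether two arbitrary knots differ by one crossing change?
\end{question}

\begin{thebibliography}{KrM}

\bibitem[CL]{CL} A. Coward and M. Lackenby, \emph{Unknotting genus one knots}, Comment. Math. Helv. 86 (2011).

\bibitem[EP]{EP} D. B. A. Epstein and R. C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988).

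\bibitem[FW]{FW} S. Friedl and H. Wilton, \emph{The membership problem for 3-manifold groups is solvable}, Algebr. Geom. Topol. 16 (2016).

\bibitem[Ga83]{Ga83} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Ga87]{Ga87} D. Gabai, \emph{Foliations and the topology of 3-manifolds. II}, J. Differential Geom. 26 (1987).

\bibitem[Ga99]{Ga99} D. Gabai, \emph{Essential laminations and Kneser normal form}, J. Differential Geom. 53 (1999).

\bibitem[GoL]{GoL} C. McA. Gordon and J. Luecke, \emph{Knots with unknotting number 1 and essential Conway spheres}, Algebr. Geom. Topol. 6 (2006).

\bibitem[Ha]{Ha} F. Haglund, \emph{Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'e. 47 (2023).

\bibitem[JS]{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no. 220.

\bibitem[Jo]{Jo} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

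\bibitem[KaM]{KaM} T. Kanenobu and H. Murakami, \emph{Two-bridge knots with unknotting number one}, Proc. Amer. Math. Soc. 98 (1986).

\bibitem[Ko]{Ko} T. Kobayashi, \emph{Minimal genus Seifert surfaces for unknotting number 1 knots}, Kobe J. Math. 6 (1989).

\bibitem[KrM]{KrM} P. Kronheimer and T. Mrowka, \emph{Gauge theory for embedded surfaces. I}, Topology 32 (1993).

\bibitem[La03]{La03} M. Lackenby, \emph{Exceptional surgery curves in triangulated 3-manifolds}, Pacific J. Math. 210 (2003).

\bibitem[La17]{La17} M. Lackenby, \emph{Elementary knot theory}, in Lectures on Geometry, Oxford Univ. Press, 2017.

\bibitem[La21]{La21} M. Lackenby, \emph{Links with splitting number one}, Geom. Dedicata 214 (2021).

\bibitem[Li]{Li} L. Q. Li, \emph{Finiteness of singular orbits of pseudo-Anosov flows}, arXiv:2608.11377.

\bibitem[Ma]{Ma} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.

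\bibitem[Mc]{Mc} D. McCoy, \emph{Alternating knots with unknotting number one}, Adv. Math. 305 (2017).

\bibitem[Sc]{Sc} M. Scharlemann, \emph{Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989).

\bibitem[ST88]{ST88} M. Scharlemann and A. Thompson, \emph{Unknotting number, genus, and companion tori}, Math. Ann. 280 (1988).

\bibitem[ST89]{ST89} M. Scharlemann and A. Thompson, \emph{Link genus and the Conway moves}, Comment. Math. Helv. 64 (1989).

\bibitem[Ta1]{Ta1} S. A. Taylor, \emph{Comparing 2-handle additions to a genus 2 boundary component}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[Ta2]{Ta2} S. A. Taylor, \emph{Band-taut sutured manifolds}, Algebr. Geom. Topol. 14 (2014).

\bibitem[Wi]{Wi} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
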